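\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Maximal quermassintegrals]{Maximal quermassintegrals of sections\\ and origin-symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n\geq 3$ and $1\leq l\leq n-2$. According to a conjecture of Makai, Martini, and \'Odor, a convex body $K\subset\R^n$ with the origin in its interior satisfies $K=-K$ whenever
\begin{align*}
W_l\big(K\cap\xi^\perp\big)=\max_{t\in\R}W_l\big((K-t\xi)\cap\xi^\perp\big)\ \ \forall\ \ \xi\in S^{n-1}.
\end{align*}
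Stephen confirmed this for polytopes when $l=1$. We prove it for polytopes and every $l$. We then disprove the general conjecture: for every $n$ and $l$ there is a $C^\infty$ counterexample with positive curvature. Our method also yields two different origin-symmetric convex bodies whose central sections have the same $l$-th quermassintegrals. In particular, Gardner's problem on the perimeters of central sections has a negative answer.
\end{abstract}

\maketitle

\section{Introduction}

By a convex body we mean a compact convex set $K\subset\R^n$ with interior points; it is origin-symmetric when $K=-K$. Our general references are \cite{Ga} and \cite{Sc}. Origin-symmetry is a hypothesis in many uniqueness theorems of geometric tomography, so one would like to detect it from the sections of the body.

Volumes of sections are known to suffice. If $K=-K$, then by Brunn's Theorem each central section $K\cap\xi^\perp$ has the largest volume among the sections parallel to it. Makai, Martini, and \'Odor \cite{MMO} showed that no other convex body has this property. A Fourier analytic proof is in \cite{RY1}, and a stability estimate is in \cite{SY}.

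Now let $W_l$ be the $l$-th quermassintegral in dimension $n-1$, and put
\begin{align*}
W_{K,\xi}(t):=W_l\big((K-t\xi)\cap\xi^\perp\big),\qquad \xi\in S^{n-1},\ t\in\R .
\end{align*}
Up to constants, $W_0$ is volume, $W_1$ is surface area, and $W_{n-2}$ is mean width. The general Brunn--Minkowski inequality \cite[Section 7.4]{Sc} shows that $W_{K,\xi}^{1/(n-1-l)}$ is concave on its support. Every origin-symmetric $K$ therefore satisfies
\begin{align}\label{max}
W_{K,\xi}(0)=\max_{t\in\R}W_{K,\xi}(t)\quad\mbox{for all}\quad\xi\in S^{n-1}.
\end{align}
The converse for $1\leq l\leq n-2$ was proposed in \cite[Problem 3.10]{MMO}. We know of two partial results. Makai and Martini \cite{MM} established an infinitesimal version at the Euclidean ball, and Stephen \cite{St} settled the case of polytopes with $l=1$. Our first theorem removes the restriction on $l$ from Stephen's result.

\begin{thm}\label{polytopes}
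Let $n\geq3$ and $1\leq l\leq n-2$. If a convex polytope $P\subset\R^n$ has the origin in its interior and satisfies \eqref{max}, then $P=-P$.
\end{thm}

Our second theorem shows that the restriction to polytopes can never be dropped.

\begin{thm}\label{smooth}
Let $n\geq3$ and $1\leq l\leq n-2$. There is a convex body $K\subset\R^n$, with $C^\infty$ boundary of positive curvature and with the origin in its interior, which satisfies \eqref{max} and has no centre of symmetry.
\end{thm}

Section 2 contains notation and three lemmas, which are not needed for Theorem \ref{polytopes}. Theorems \ref{polytopes} and \ref{smooth} are proved in Sections 3 and 4. In Section 5 we adapt the second proof to answer Gardner's question \cite[Problem 7.6]{Ga} on the perimeters of central sections.

\section{Notation \& Auxiliary Lemmas}

Throughout, $j:=n-1-l\geq1$. On a closed convex hypersurface, $X$ is the position vector, $\nu$ the outer unit normal, $h:=\ip X\nu$, and $\xi_T$ the tangential part of a vector $\xi$. Let $\sigma_i$ be the $i$-th elementary symmetric function of the principal curvatures. The Newton tensors are $T_0:=\mathrm{Id}$ and $T_{i+1}:=\sigma_{i+1}\mathrm{Id}-T_i\,d\nu$. We use the following classical facts; see \cite{Re}.
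\begin{itemize}
\item $\operatorname{div}T_i=0$ and $\operatorname{tr}(T_i\,d\nu)=(i+1)\sigma_{i+1}$.
\item For a unit tangent vector $e$, $\ip{T_ie}e$ is the $i$-th elementary symmetric function of the second fundamental form restricted to $e^\perp$.
\item If the boundary of a smooth convex body in $\R^{n-1}$ moves with normal velocity $\varphi$, then $W_l$ changes at a rate proportional to $\int\varphi\,\sigma_l\,dA$. We rescale $W_l$ so that the constant is $1$.
\end{itemize}

Let $H^s$ be the $L^2$ Sobolev space on $S^{n-1}$, and fix an integer $k>n+1$, so that $H^{k+1}\subset C^3$. Let $K_f$ be the body with radial function $e^f$. On the open set $\mathcal U$ of $f\in H^{k+1}$ for which $K_f$ is convex with positive curvature, define
\begin{align*}
\Phi(f)(\xi):=W_{K_f,\xi}(0),\qquad G(f)(\xi):=W_{K_f,\xi}'(0).
\end{align*}
Both maps commute with $O(n)$, and $G(f)$ is an odd function. Hence
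\begin{align}\label{odd}
G(f-g)=-G(f+g)\quad\mbox{for even $f$ and odd $g$.}
\end{align}
By concavity, $K_f$ satisfies \eqref{max} if and only if $G(f)=0$.

\begin{lem}\label{analytic}
The maps $G:\mathcal U\to H^{k+(n-2)/2}$ and $\Phi:\mathcal U\to H^{k+1+(n-2)/2}$ are real analytic.
\end{lem}

\begin{proof}
Put $J:=(1+|\nabla f|^2-\ip{\nabla f}\xi^2)^{1/2}\geq1$. In the direction $x\in S^{n-1}\cap\xi^\perp$, the section $K_f\cap\xi^\perp$ has boundary point, unit normal, and normal velocity (as $t$ varies)
\begin{align*}
X=e^fx,\qquad u=\big(x-\nabla f+\ip{\nabla f}\xi\xi\big)/J,\qquad s=\ip{\nabla f}\xi/J .
\end{align*}
Its measure $\sigma_l\,dA$ is a constant multiple of the form $\det(\xi,u,du,\dots,du,dX,\dots,dX)$, with $l$ copies of $du$. The integrals of $s$, $\ip Xu$, and $-\ip X{Z\xi}s$ against this measure are, respectively, $G(f)$, $j\Phi(f)$, and the derivative of $\Phi(f)$ along the rotation field $\xi\mapsto Z\xi$.

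The formulas above define $X,u,s$ for all $(x,\xi)\in S^{n-1}\times S^{n-1}$. For any $N$, their components depend analytically on $f$ as elements of the Banach algebra $\mathfrak B:=C^N_\xi(H^k_x)$. So it is enough to prove that, for large $N$, the multilinear map
\begin{align*}
\Lambda(a_0,\dots,a_{n-2})(\xi):=\int_{S^{n-1}\cap\xi^\perp}a_0\,d_xa_1\wedge\dots\wedge d_xa_{n-2}
\end{align*}
is bounded from $\mathfrak B^{n-1}$ to $H^{k+(n-2)/2}$.

Apply at most $k$ rotation fields. Since $\Lambda$ commutes with $SO(n)$, they are distributed among the $a_i$ by the Leibniz rule. By Stokes' Theorem $\Lambda$ is alternating, so in each term the argument with the most derivatives can be moved to the first position. The others carry at most $k/2$ derivatives, so they are $C^1$ in $x$. Each term thus equals $\int_{S^{n-1}\cap\xi^\perp}a(x,\xi)\,dx$ with $a$ bounded in $C^{N-k}_\xi(L^2_x)$. The spherical Radon transform maps $L^2$ to $H^{(n-2)/2}$, as its multipliers are $O(m^{-(n-2)/2})$ \cite{Gr}. Expanding $a$ in spherical harmonics of $\xi$ therefore bounds each term in $H^{(n-2)/2}$ once $N$ is large.
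\end{proof}

Below, $\delta$ is the Dirac distribution, and functions on $S^{n-1}$ are transferred radially to $\partial K_f$.

\begin{lem}\label{linear}
Let $f\in\mathcal U$ be smooth and even, and put $\Theta:=\ip{T_l\xi_T}{\xi_T}|\xi_T|^{-l-2}$ on $\partial K_f$. Then
\begin{align}\label{dPhi}
d\Phi(f)g=\int\delta(\ip X\xi)\,gh\,\Theta\,dA,\qquad dG(f)g=-\int\delta'(\ip X\xi)\,gh\,\Theta\,dA .
\end{align}
With $V:=X_T+(l+2)h\ip\nu\xi|\xi_T|^{-2}\xi_T$, we also have
\begin{align}\label{dG}
dG(f)g=\int\delta(\ip X\xi)\,\frac{h\ip{T_l\nabla g}{\xi_T}-g\ip{T_{l+1}\xi_T}V}{|\xi_T|^{l+2}}\,dA .
\end{align}
Between the spaces of Lemma \ref{analytic}, $dG(f)$ is Fredholm on odd functions and $d\Phi(f)$ is Fredholm on even functions. Both are invertible when $f=0$.
\end{lem}

\begin{proof}
The variation $g$ moves $\partial K_f$ with normal velocity $gh$, and moves the boundary of a section with normal velocity $gh/|\xi_T|$. By Meusnier's Theorem, the section has $\sigma_l=\Theta$. Its area element is $\delta(\ip X\xi-t)|\xi_T|\,dA$. This gives \eqref{dPhi}.

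Integrating by parts, $dG(f)g=\int\delta(\ip X\xi)\operatorname{div}\big(gh|\xi_T|^{-l-2}T_l\xi_T\big)dA$. Expand the divergence using
\begin{align*}
\nabla h=d\nu(X_T),\qquad\nabla\xi_T=-\ip\nu\xi d\nu,\qquad\nabla|\xi_T|^2=-2\ip\nu\xi d\nu(\xi_T),
\end{align*}
and substitute $T_l\,d\nu=\sigma_{l+1}\mathrm{Id}-T_{l+1}$. On $\xi^\perp$ we have $\ip{X_T}{\xi_T}=-h\ip\nu\xi$, so the terms with $\sigma_{l+1}$ have total coefficient $-1+(l+2)-(l+1)=0$. What remains is \eqref{dG}.

Regard even and odd functions as sections of line bundles over $\R P^{n-1}$. The kernels in \eqref{dPhi} are conormal to the hypersurface $\ip x\xi=0$ of $\R P^{n-1}\times\R P^{n-1}$, and their principal symbols do not vanish because $h\Theta>0$ there. The conormal bundle of this hypersurface defines a homogeneous canonical diffeomorphism of $T^*\R P^{n-1}\setminus0$ \cite[Chapter VI]{GS}. We thus have elliptic Fourier integral operators associated with a canonical diffeomorphism, of orders $-(n-2)/2$ and $1-(n-2)/2$. On a closed manifold, such an operator of order $m$ has a two-sided parametrix and is Fredholm from $H^s$ to $H^{s-m}$ \cite[Section 25.3]{H}.

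For $f=0$, the Funk--Hecke Theorem shows that the multipliers are non-zero multiples of $P_m(0)$ and $P_m'(0)$, where $P_m$ is the Legendre polynomial of dimension $n$. These are non-zero for even and odd $m$, respectively \cite{Gr}.
\end{proof}

We recall some functional analysis; see \cite{D,SZ}. An analytic family of Fredholm operators on an interval, invertible at one point, has a meromorphic inverse. For an invertible real operator $T=\mathrm{Id}+\mbox{compact}$, the Leray--Schauder sign $\sgn T$ is $-1$ raised to the total algebraic multiplicity of the negative eigenvalues. It is multiplicative and locally constant.

A \emph{bordering} of a continuous family $T_t$ of Fredholm operators of index zero consists of linear maps $R_-$ from $\R^d$ and $R_+$ to $\R^d$, continuous in $t$, for which
\begin{align*}
(g,\alpha)\mapsto(T_tg-R_-\alpha,\,R_+g)
\end{align*}
is invertible. Borderings exist locally in $t$, with the range of $R_-$ in any given dense subspace. Solving $T_tg=R_-\alpha$, $R_+g=\beta$ gives $\alpha=\Delta(t)\beta$; we call $\Delta(t)$ the \emph{reduced matrix}. Block elimination shows that $T_t$ is invertible exactly when $\Delta(t)$ is. If $T_t=\mathrm{Id}+\mbox{compact}$, it also shows that
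\begin{align}\label{sign}
\sgn T_t\cdot\sgn\det\Delta(t)\quad\mbox{is independent of $t$.}
\end{align}

Our last lemma is the source of the counterexample. From now on, $P_4(y)=Q(y^2)$ is the Legendre polynomial of degree $4$ for the sphere $S^l$, with $Q(1)=1$. Note that $Q(0)\neq0$. Put $A:=1+l/2$. Then
\begin{align}\label{beta}
\int_0^1x^{p-1}Q(x)(1-x)^{A-2}dx=\frac{\Gamma(A-1)\Gamma(p)}{\Gamma(p+A+1)}\Big(p-\frac12\Big)\Big(p-\frac32\Big).
\end{align}
Indeed, the integral is the displayed quotient times a monic quadratic, and it vanishes at $p=\frac12,\frac32$ because $P_4$ is orthogonal to $1$ and $y^2$.

Let $\mathrm B$ be the beta function. For $0\leq\kappa<1$ and $\Re p>0$, define
\begin{align*}
\Psi(x)&:=\Big(\frac{1-x}{1-\kappa x}\Big)^{A-1},&M(p)&:=-\int_0^1x^{p-1}Q\,\Psi'\,dx,\\
E(p)&:=\int_0^1x^{p-1}Q'\,\Psi\,dx,&\Omega(p)&:=E(p)+AQ(0)\mathrm B(p,A).
\end{align*}
Standard endpoint asymptotics \cite[Chapter II]{Er} give
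\begin{align}\label{growth}
|M(p)|\asymp|p|^{1-A},\qquad|\mathrm B(p,A)|\asymp|p|^{-A},\qquad E(p)=O(|p|^{-A})
\end{align}
as $p\to\infty$ in $\Re p\geq\frac12$.

\begin{lem}\label{zeros}
There is a $\kappa\in(0,1)$ such that
\begin{enumerate}[(i)]
\item $M>0$ on $[\frac12,\infty)$;
\item $M$ has no zeros with $\Re p\geq1$;
\item $M$ has a zero $p_1$ with $\Re p_1>\frac12$ and $\Omega(p_1)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $-\Psi'=(A-1)(1-\kappa)(1-x)^{A-2}(1-\kappa x)^{-A}$. Expanding the last factor and using \eqref{beta} gives $M=(1-\kappa)\Gamma(A)\Gamma(p)\widetilde M/\Gamma(p+A+1)$, where
\begin{align*}
\widetilde M:=\sum_{i\geq0}\Big(p+i-\frac12\Big)\Big(p+i-\frac32\Big)\phi_i\kappa^i,\qquad\phi_i:=\frac{(A)_i(p)_i}{i!\,(p+A+1)_i}.
\end{align*}

We first show, for every $\kappa\in(0,1)$, that non-real zeros have $\Re p<1$. We may assume $\Im p>0$. Put $\vartheta:=\kappa\,\partial_\kappa$, $\tau:=A\kappa/(1-\kappa)$, $V_0:=\sum\phi_i\kappa^i$, and $V_1:=\vartheta V_0/p$. The recurrence for $\phi_i$ gives $\vartheta V_1=\tau V_0-(p+A)V_1$, and then
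\begin{align*}
\widetilde M/p=(p-A-2)(V_0+V_1)+\Big(A+\tau+\frac3{4p}\Big)V_0 .
\end{align*}
The function $Z:=-\Im(V_1\overline{V_0})-|V_1|^2\Im p/(2\tau)$ is $O(\kappa)$ as $\kappa\to0$, and satisfies
\begin{align*}
\vartheta Z+(A+\Re p)Z=|V_1|^2\Big(1+\frac{A+\Re p}{2\tau}+\frac1{2A\kappa}\Big)\Im p .
\end{align*}
Hence $Z>0$, so that $V_0\neq0$ and $\Im(V_1/V_0)<0$. At a zero of $\widetilde M$,
\begin{align*}
1+\frac{V_1}{V_0}=\frac dp+\frac{A+\tau+d}{A+2-p},\qquad d:=\frac3{4(A+2)}.
\end{align*}
Taking imaginary parts gives $|A+2-p|^2>(1+A/d)|p|^2\geq(A+1)^2|p|^2$. This means $A|p|^2+2\Re p<A+2$, so $\Re p<1$.

Next let $p$ be real. If $p=\frac12$ or $p\geq\frac32$, then $\widetilde M>0$ for all $\kappa>0$. If $\frac12<p<\frac32$, only the term $i=0$ is negative, and $\widetilde M\to\infty$ as $\kappa\to1$ because $\phi_i\asymp i^{-2}$. So $\widetilde M$ has exactly one zero $\kappa(p)\in(0,1)$, which is simple. The function $\kappa(p)$ is analytic and tends to $0$ at both ends of $(\frac12,\frac32)$. Let $p_0$ be a point where it is largest. Then (i) and (ii) hold for every $\kappa>\kappa(p_0)$.

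For $\kappa=0$, integration by parts and \eqref{beta} give $E(\frac32)=0$, so $\Omega(\frac32)\neq0$. Thus the analytic function $p\mapsto\Omega(p)|_{\kappa=\kappa(p)}$ is not identically zero, and it has no zeros in a punctured complex neighbourhood of $p_0$. By the Open Mapping Theorem, any $\kappa$ slightly larger than $\kappa(p_0)$ equals $\kappa(p_1)$ for some $p_1$ in that neighbourhood. This is (iii).
\end{proof}

\section{Proof of Theorem \ref{polytopes}}

Let $P$ be as in the theorem. In the first part we pair each vertex with an opposite vertex having the same edge directions. In the second part we show that paired vertices are reflections of one another.

Analytic continuation in $\xi$ was used for perimeters in \cite{Y} and \cite{St}, and the final passage along the edges of $P$ is also in \cite{St}. We can treat all $l$ because we group terms by vertices, after which only the positivity, boundedness, and analyticity of the external angles matter.

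\subsection{First Part}

Call $\xi$ generic if it is orthogonal to no vertex and no edge of $P$. Let $F$ be a $(j+1)$-dimensional face, $N_F$ its normal cone, and $\xi_F$ the projection of $\xi$ onto $\mathrm{span}(F-F)$. Brion's formula \cite{B} states that
\begin{align*}
\int_Fe^{-s\ip x\xi}dx=s^{-j-1}\sum_{v}e^{-s\ip v\xi}R_{F,v}(\xi)
\end{align*}
for generic $\xi$ and $s>0$, where $v$ runs over the vertices of $F$. Here $R_{F,v}$ is obtained by triangulating the tangent cone of $F$ at $v$ without new rays. It is a positive combination of terms $\prod_{i=0}^j\ip{e_i}\xi^{-1}$, where the $e_i$ are edge vectors of $F$ issuing from $v$, and each such edge occurs in some term. Inverting the Laplace transform,
\begin{align*}
\mathrm{vol}_j\big(F\cap\{t\xi+\xi^\perp\}\big)=\frac{|\xi_F|}{j!}\sum_v(t-\ip v\xi)_+^j\,R_{F,v}(\xi).
\end{align*}

If $t\xi+\xi^\perp$ contains no vertex, its non-empty intersections with these faces $F$ are the $j$-dimensional faces of the section of $P$. The normal cone of such an intersection is the projection of $N_F$ onto $\xi^\perp$. Its external angle, multiplied by $|\xi_F|$, is therefore
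\begin{align*}
\omega_F(\xi):=|\xi_F|^2\int_{N_F}e^{-\pi(|y|^2-\ip y\xi^2)}dy\in(0,1].
\end{align*}
All the $\omega_F$ are analytic on $\Sigma:=\{\xi\in S^{n-1}:\xi_F\neq0\mbox{ for all }F\}$. This set is connected, since we have removed subspheres of codimension $j+1\geq2$.

Up to a constant, $W_l$ is the sum of the volumes of the $j$-dimensional faces weighted by their external angles \cite[Section 4.2]{Sc}. So $W_{P,\xi}(t)$ is a positive multiple of
\begin{align*}
\sum_v(t-\ip v\xi)_+^j\,c_v(\xi),\qquad c_v:=\sum_{F\ni v}\omega_FR_{F,v}.
\end{align*}
Differentiating at $t=0$, we obtain from \eqref{max} that
\begin{align}\label{chamber}
\sum_{v:\,\ip v\xi<0}\ip v\xi^{j-1}c_v(\xi)=0
\end{align}
for generic $\xi$. The hyperplanes $v^\perp$ cut $S^{n-1}$ into chambers, and on each chamber the index set in \eqref{chamber} is constant. Keep this index set fixed and clear the denominators $\ip{e_i}\xi$. The result is analytic on $\Sigma$, so the identity belonging to one chamber holds for \emph{every} generic $\xi$.

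Fix a vertex $v$, and subtract the identities of two chambers separated only by $v^\perp$. If $v$ were the only vertex on the line $\R v$, we would get $c_v\equiv0$. This is impossible, because $c_v>0$ in the interior of the cone
\begin{align*}
C_v:=\{\xi:\ip{x-v}\xi\geq0\mbox{ for all }x\in P\}.
\end{align*}
Since the origin is interior, $\R v$ contains exactly one other vertex $\widetilde v=-\lambda(v)v$, with $\lambda(v)>0$. The subtraction gives
\begin{align}\label{pair}
c_v=(-\lambda(v))^{j-1}c_{\widetilde v}.
\end{align}

Let $e$ be an edge vector issuing from $v$. Choose a unit vector $\xi_0$ in the relative interior of the facet $C_v\cap e^\perp$ of $C_v$, orthogonal only to those edges of $P$ which are parallel to $e$. Let $\xi\to\xi_0$ from the interior of $C_v$. All terms of $c_v(\xi)$ are positive, and $\omega_F(\xi_0)>0$ because $\dim F\geq2$. Hence $c_v(\xi)\to\infty$. By \eqref{pair}, $c_{\widetilde v}$ is unbounded near $\xi_0$, so some edge at $\widetilde v$ is parallel to $e$.

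\subsection{Second Part}

Let $[u,v]$ be an edge of $P$. Each of $\widetilde u$ and $\widetilde v$ lies on an edge parallel to $[u,v]$. These edges are sides of the polygon $P\cap\mathrm{span}(u,v)$, and neither is $[u,v]$. A polygon has at most two sides in a given direction, so they coincide. Thus $\widetilde u-\widetilde v$ is parallel to $u-v$, which means $\lambda(u)=\lambda(v)$.

The graph of $P$ is connected, so $\lambda$ is constant. Finally, $\lambda(v)\lambda(\widetilde v)=1$ gives $\lambda=1$, and $P=-P$. \qed

\section{Proof of Theorem \ref{smooth}}

Every even $f$ solves $G(f)=0$. We find other solutions by bifurcation from bodies invariant under $O(l+1)\times O(j)$. The first part reduces one component of $dG$ to an operator in a single variable. The second and third parts study this operator when the boundary has a conical piece, truncated near its tip. The non-real zeros from Lemma \ref{zeros} make the sign of the operator oscillate as the truncation approaches the tip. The fourth part turns a change of sign into a non-symmetric solution.

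The use of the Mellin transform at a conical point goes back to Kondrat'ev \cite{Ko}, and bifurcation from a change of sign to Krasnosel'skii \cite{Kr}.

We write $\widehat\varphi(z):=\int_0^\infty r^{-z}\varphi(r)\,dr/r$. For an interval $I$, let $\HH_b(I)$ be the Hilbert space of functions with $r^{-b}\varphi,\ r^{1-b}\varphi'\in L^2(I,dr/r)$, and put $\HH_b:=\HH_b(0,\infty)$. For $b>0$, the norm of $\HH_b$ is equivalent to the $L^2$ norm of $z\widehat\varphi$ on the line $\Re z=b$.

Fix $\kappa$ as in Lemma \ref{zeros}, and set
\begin{align*}
c:=\sqrt{\kappa/(1-\kappa)},\qquad p:=1-z/2,\qquad D(z):=(z+1)(z+3)\mathrm B(p,A).
\end{align*}
The argument of $M$, $E$, and $\Omega$ is always $p$. By \eqref{growth} and Lemma \ref{zeros}, the zeros of $z\mapsto M(p)$ in $\Re z<1$ form a finite set $\mathcal Z$ of non-real numbers with positive real parts. Fix $0<b<b'<1$ such that $b<\Re z<b'$ on $\mathcal Z$.

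\subsection{First Part}

A \emph{profile} is a non-decreasing function $v:(0,\infty)\to(0,\infty)$ with $v(r)=r$ outside a compact interval. It is \emph{regular} if it is smooth and $v'>0$. A regular profile defines a hypersurface in $\R^{l+1}\times\R^j$ by
\begin{align*}
X=R(r)\,(r\omega,\omega'),\qquad\omega\in S^l,\ \ \omega'\in S^{j-1},\qquad\frac{R'}R=-\frac v{1+rv},\quad R(0)=1 .
\end{align*}
The radius $\rho:=|X|$ is constant near $r=0$ and near $r=\infty$, so $f_v:=\log\rho$ is a smooth even function on $S^{n-1}$. The profile $v=r$ gives the unit ball. With $N:=\sqrt{1+v^2}$, we have
\begin{align*}
\nu=(v\omega,\omega')/N,\qquad h=R(1+rv)/N,\qquad h\,dA=R^nr^l\,dr\,d\omega\,d\omega'.
\end{align*}
The principal curvatures in the $r$, $\omega$, and $\omega'$ directions, multiplied by $NRr$, are
\begin{align*}
k_0:=rv'(1+rv)/N^2,\qquad v\ \ (l\mbox{ times}),\qquad r\ \ (j-1\mbox{ times}).
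\end{align*}
In particular, $f_v\in\mathcal U$.

Let $Y$ and $Y'$ be spherical harmonics on $S^l$ and $S^{j-1}$ of degrees $4$ and $1$. Consider the odd function and the direction
\begin{align}\label{mode}
g=\rho^{1-j}\gamma(r)Y(\omega)Y'(\omega'),\qquad\xi=\zeta/|\zeta|,\quad\zeta=(-e,qe'),
\end{align}
where $e\in S^l$, $e'\in S^{j-1}$, and $q>0$. For now, $\gamma\in C_c^\infty(0,\infty)$.

Let $\mu$ and $\mu'$ be the probability distributions of $y:=\ip\omega e$ and $y':=\ip{\omega'}{e'}$. Their densities are proportional to $(1-y^2)^{A-2}$ and $(1-y'^2)^{(j-3)/2}$, except that $y'=\pm1$ when $j=1$. Given $y$, the averages of $Y$ and $\ip{\nabla Y}e$ are $P_4(y)Y(e)$ and $(1-y^2)P_4'(y)Y(e)$. The same holds for $Y'$ with the polynomial $y'$. Also, $\ip X\zeta=R(qy'-ry)$. Hence \eqref{dG} becomes
\begin{gather}
dG(f_v)g(\xi)=|S^l||S^{j-1}|\,Y(e)Y'(e')\,\frac{|\zeta|^2}q\,\mathcal T_v\gamma(q),\nonumber\\
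\mathcal T_v\gamma(q)=\int_0^\infty\!\!\iint\frac qr\,\delta\Big(y-\frac{qy'}r\Big)d\mu\,d\mu'\Big[w_1\,d\gamma+w_2\gamma\,dv+w_3\gamma\,\frac{dr}r\Big].\label{T}
\end{gather}
Here the square bracket stands for
\begin{align*}
\frac{(1+r^2)^{(1-j)/2}}{N^l|\zeta|^2|\xi_T|^{l+2}}\bigg\{&-\frac{(1+rv)^2}{N^2}\,t_0\,yy'P_4\,\big(d\gamma+(1-j)\gamma\,d\log\rho\big)\\
&+\Big(-t_1(1-y^2)y'P_4'+t_2\,rq(1-y'^2)P_4-\frac{|\zeta|y'P_4\,\Xi}{1+rv}\Big)\gamma\,\frac{dr}r\bigg\},
\end{align*}
where $t_0,t_1,t_2$ are the eigenvalues of $(NRr)^lT_l$ in the three principal directions, and $\Xi:=R^{-1}(NRr)^{l+1}\ip{T_{l+1}\xi_T}V$. This expression does not involve $R$ and is affine in $k_0$. The part containing $k_0\,dr/r=(1+rv)N^{-2}dv$ is $w_2\gamma\,dv$.

On the support of the kernel, $q=ry/y'$, so we regard $w_i$ as a function of $(r,v,y,y')$. It is unchanged when $(y,y')$ changes sign. There, the three components of $\zeta_T$ have squared lengths $(1+rv)^2y^2/N^2$, $1-y^2$, and $q^2(1-y'^2)$, while $X_T$ lies in the $r$ direction. We need three properties.
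\begin{enumerate}[(a)]
\item The $w_i$ are polynomials in $y,y',1/|\zeta|,q/|\zeta|$, and $|\xi_T|^{-1}$, with coefficients analytic in $r,v\geq0$. Moreover, $|\xi_T|\geq h/\rho\geq(N\sqrt{1+r^2})^{-1}$.
\item At $y=y'=1$, we have $w_2=0$, and $w_1<0$ if $v>0$. Indeed, $\xi_T$ then lies in the $r$ direction, where the eigenvalues of the Newton tensors do not involve $k_0$.
\item At $r=0$, we have $q=0$, $\Xi=0$, $t_0=v^l$, and $t_1=k_0v^{l-1}$. So $w_3=0$ and
\begin{align*}
w_1=-\frac{v^l\,yy'P_4(y)}{(1+v^2(1-y^2))^A},\qquad w_2=-\frac{v^{l-1}(1-y^2)y'P_4'(y)}{(1+v^2(1-y^2))^A}.
\end{align*}
\end{enumerate}

For $0<\Re z<1$, Fubini's Theorem gives
\begin{align}\label{That}
\widehat{\mathcal T_v\gamma}(z)=2\int_0^\infty r^{-z}\Big[m_1\,d\gamma+m_2\gamma\,dv+m_3\gamma\,\frac{dr}r\Big],
\end{align}
where $m_i(z;r,v):=\iint_{y,y'>0}y^{-z}y'^{\,z-1}w_i\,d\mu\,d\mu'$.

For the ball there is a simpler formula. Put $\varpi(r):=r^l(1+r^2)^{1-n/2}$. Then \eqref{dPhi} gives
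\begin{align*}
\mathcal T_v\gamma(q)=-2\binom{n-2}l\,q\frac d{dq}\iint_{y,y'>0}(\varpi\gamma)\Big(\frac{qy'}y\Big)\frac{P_4(y)}y\,d\mu\,d\mu'.
\end{align*}
Transform this for $-1<\Re z<0$, use \eqref{beta}, and continue analytically to $\Re z<1$. We find that, for the ball,
\begin{align}\label{ball}
\widehat{\mathcal T_v\gamma}=2z\,m_0\,\widehat{\varpi\gamma},\qquad m_0(z):=c_0\,\frac{D(z)}z\int_{y'>0}y'^{\,z}d\mu',
\end{align}
with a constant $c_0\neq0$. The last integral is a beta function or a constant, so $m_0$ has no zeros in $0<\Re z<1$.

\begin{lem}\label{symbol}
Let $0<\theta<\Re z<1$, with $\Re z$ fixed. For $r,v,\widetilde v\geq0$ in a bounded set,
\begin{gather*}
m_i/m_0=a_i(r,v)+e_i(z;r,v),\qquad a_i:=-\binom{n-2}l^{-1}w_i\big|_{y=y'=1},\\
|e_i(z;r,v)|\leq\frac C{|z|},\qquad|e_i(z;r,v)-e_i(z;0,\widetilde v)|\leq C\,\frac{r^\theta+|v-\widetilde v|}{|z|}.
\end{gather*}
The constants are locally uniform in $\Re z$. The functions extend holomorphically, with the same bounds, to $r$ in a thin sector and $v$ near the positive axis.
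\end{lem}

\begin{proof}
Substitute $y=e^{-s}$ and $y'=e^{-s'}$. Then $m_i$ is a Laplace integral with kernel $e^{-(1-z)s-zs'}$ and endpoint singularities $s^{l/2-1}$ and $s'^{(j-3)/2}$. For $j=1$ there is no integration in $s'$.

By (a), every derivative of $w_i$ in $(s,s')$ is bounded. Since $q\leq re^{s'}$, every derivative of $w_i(r,v)-w_i(0,\widetilde v)$ is $O(r^\theta e^{\theta s'}+|v-\widetilde v|)$. These bounds persist in the stated complex region.

Now apply, in each variable, the endpoint formula \cite[Chapter II]{Er}
\begin{align*}
\int_0^\infty e^{-zs}s^{a-1}\varphi(s)\,ds=\Gamma(a)\varphi(0)z^{-a}+O(|z|^{-a-1}),\qquad a>0 .
\end{align*}
Its error is controlled by finitely many of the quantities $\sup e^{-\theta' s}|\varphi^{(i)}|$, for any $\theta'<\Re z$. The leading term of $m_i$ is a constant multiple of $(1-z)^{-l/2}z^{-(j-1)/2}\,w_i|_{y=y'=1}$. By Stirling's formula, $m_0$ has the same expansion with $-\binom{n-2}l$ in place of $w_i$.
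\end{proof}

By (b), $a_2=0$, and $a_1>0$ for $v>0$. Also $a_1(r,r)=\varpi(r)$. Define $\mathcal A_v$ by
\begin{align}\label{A}
\widehat{\mathcal A_v\gamma}(z):=\frac1{z\,m_0(z)}\int_0^\infty r^{-z}\Big[m_1\,d\gamma+m_2\gamma\,dv+m_3\gamma\,\frac{dr}r\Big].
\end{align}
This makes sense for any profile if we integrate along the graph of $v$, with jumps filled in by vertical segments. By Lemma \ref{symbol}, $\mathcal A_v\gamma\in\HH_b$.

By \eqref{ball}, $\mathcal A_v\gamma-\varpi\gamma$ depends only on the restriction of $\gamma$ to a compact interval outside which $v=r$. So $S_v:\varpi\gamma\mapsto\mathcal A_v\gamma$ extends to a bounded operator on $\HH_b$. Let $J_v$ be the automorphism of $\HH_b$ which multiplies derivatives by $a_1(r,v(r))/\varpi(r)$. Then
\begin{align*}
\mathcal N_v:=S_vJ_v^{-1}=\mathrm{Id}+\mbox{compact},
\end{align*}
because the $e_i$ give Hilbert--Schmidt kernels and the term $a_3\gamma$ contains no derivative.

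The operator $\mathcal N_v$ is norm continuous under a.e.\ convergence of profiles which equal $r$ outside a fixed compact interval. This follows by dominated convergence in the kernels. In the term with $dv$, one uses $v$ as the variable: the inverse profiles also converge a.e., and the unit ball of $\HH_b$ is locally equicontinuous.

Finally, let $v$ be regular, and suppose only that $g$ in \eqref{mode} belongs to $C^1(S^{n-1})$. Then $\gamma$ and $r\gamma'$ are bounded. So $\gamma$ can be approximated by test functions in such a way that $\varpi\gamma$ converges in $\HH_b$ and $g$ converges in $L^2$. As $dG(f_v)$ is continuous on distributions and $m_0$ is bounded on $\Re z=b$, we still have
\begin{align}\label{link}
\widehat{\mathcal T_v\gamma}=2z\,m_0\,\widehat{S_v(\varpi\gamma)}\quad\mbox{on }\Re z=b .
\end{align}

\subsection{Second Part}

For $\eta>0$ and $0<\varepsilon<1$, let $v_{\eta,\varepsilon}(r)$ equal $c$ on $(\varepsilon\eta,\eta)$ and $r$ elsewhere. This is a profile when $\varepsilon\eta\leq c\leq\eta$, but \eqref{A} makes sense for every $\eta>0$. We will compute at $\eta=0$ and then continue analytically in $\eta$.

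Use (c), the substitution $x=y^2$, and $\int_0^cv^{l-1}(1+tv^2)^{-A}dv=c^l(1+tc^2)^{1-A}/l$. We obtain
\begin{align}\label{model}
\frac{m_1(z;0,c)}{z\,m_0}=c_1\frac MD,\qquad\frac1{z\,m_0}\int_0^cm_2(z;0,v)\,dv=c_1\frac ED,
\end{align}
with the same real constant $c_1\neq0$. For an interval $I$, define $F$, $\mathcal C_I\gamma$, and (if $I\subset(0,1)$) $\mathcal P_{\eta,I}\gamma$ by
\begin{gather*}
\widehat F:=\frac ED,\qquad\widehat{\mathcal C_I\gamma}:=\frac MD\int_Ir^{-z}d\gamma,\\
\widehat{\mathcal P_{\eta,I}\gamma}:=\frac1{c_1z\,m_0}\int_Ir^{-z}\Big[\big(m_1(z;\eta r,c)-m_1(z;0,c)\big)d\gamma+m_3(z;\eta r,c)\gamma\,\frac{dr}r\Big].
\end{gather*}

For $v=v_{\eta,\varepsilon}$, the restriction of $c_1^{-1}\mathcal A_v\gamma$ to $(\varepsilon\eta,\eta)$ depends only on the restriction of $\gamma$. After rescaling $r$ by $\eta$, it defines an operator $B_\varepsilon$ on $\HH_b(\varepsilon,1)$. To compute it, extend $\gamma$ by $\gamma(1)\chi_1(r)$ and $\gamma(\varepsilon)\chi_1(r/\varepsilon)$, where $\chi_1\in C_c^\infty(\frac12,2)$ is fixed and $\chi_1(1)=1$. We get
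\begin{align}\label{B}
B_\varepsilon\gamma=\big(\mathcal C_{(\varepsilon,1)}+\mathcal P_{\eta,(\varepsilon,1)}\big)\gamma-\gamma(1)F^+_\eta+\gamma(\varepsilon)F^-_{\varepsilon\eta}(\cdot/\varepsilon)\quad\mbox{on }(\varepsilon,1).
\end{align}
Each of the last two terms collects one jump of $v$ and the adjacent cut-off.

Lemma \ref{symbol} has the following consequences.
\begin{itemize}
\item $F^\pm_\eta\in\HH_b\cap\HH_{b'}$ is analytic in $\eta>0$ and tends to $F$ as $\eta\to0$. The jump gives this limit by \eqref{model}. The cut-off contributes $o(1)$, since $dv=O(\eta)\,dr$ there and $m_1=m_3=0$ at $r=v=0$.
\item $\mathcal P_{\eta,I}:\HH_b(I)\to\HH_b\cap\HH_{b'}$ is bounded uniformly in $I$, is analytic in $\eta>0$, and tends to $0$ as $\eta\to0$. Indeed, $r(\mathcal P_{\eta,I}\gamma)'$ is obtained from $\gamma$ and $r\gamma'$ by multipliers of size $O(\eta r)$ and kernels of size $O((\eta r)^\theta/|z|)$. The kernels are Hilbert--Schmidt if we take $0<\theta<b$ on $\Re z=b$, and $b'-b<\theta<b'$ on $\Re z=b'$.
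\item For the same reason, the norm of $\mathcal P_{\eta,I}:\HH_b(I)\to\HH_b$ becomes small if either the input or the output is cut off to a small neighbourhood of $r=0$.
\end{itemize}

The two ends of $(\varepsilon,1)$ lead to the operators
\begin{align*}
B^+_\eta\gamma&:=\big(\mathcal C_{(0,1)}+\mathcal P_{\eta,(0,1)}\big)\gamma-\gamma(1)F^+_\eta&&\mbox{on }\HH_b(0,1),\\
B^-\gamma&:=\mathcal C_{(1,\infty)}\gamma+\gamma(1)F&&\mbox{on }\HH_b(1,\infty).
\end{align*}
We write $B_0^+$ for the limit of $B_\eta^+$ as $\eta\to0$, and $\mathbb H_b$ for the $L^2$ Hardy space of the half-plane $\Re z<b$. In that half-plane, $D/M$ is holomorphic and $O(1+|z|)$, and $E/M\in\mathbb H_b$.

\begin{lem}\label{outer}
There is an $\eta>c$ for which $\gamma\mapsto(B^+_\eta\gamma,\gamma(1))$ is an isomorphism onto $\HH_b(0,1)\times\R$, and for which the preimage $\gamma_*$ of $(0,1)$ satisfies
\begin{align}\label{expansion}
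\gamma_*(r)-\sum_{\lambda\in\mathcal Z}r^\lambda\pi_\lambda(\log r)\in\HH_{b'}(0,1)
\end{align}
with polynomials $\pi_\lambda$ which are not all zero.
\end{lem}

\begin{proof}
First let $\eta=0$. By the Paley--Wiener Theorem, $\gamma\mapsto U(z):=\int_0^1r^{-z}d\gamma$ identifies $\HH_b(0,1)$, after complexification, with $\mathbb H_b$. Also $\gamma(1)=U(0)$. The only possible singularities of $(MU-\gamma(1)E)/D$ in $\Re z<b$ are simple poles at $-1$ and $-3$. Its inverse transform therefore equals $\alpha_1r^{-1}+\alpha_3r^{-3}$ for $r>1$. So $B^+_0\gamma=\varphi$ if and only if
\begin{align}\label{U}
MU=\gamma(1)E+D\Big(\int_0^1r^{-z}\varphi\,\frac{dr}r+\frac{\alpha_1}{z+1}+\frac{\alpha_3}{z+3}\Big)
\end{align}
for some $\alpha_1,\alpha_3$ with $\alpha_1+\alpha_3=\varphi(1)$.

Prescribe $\varphi$ and the number $\gamma(1)$. Every such pair $\alpha_1,\alpha_3$ gives some $U\in\mathbb H_b$, as one sees by integrating by parts in \eqref{U}. Changing the pair adds to $U$ an arbitrary multiple of $\mathrm B(p,A)/M$, which is non-zero at $z=0$. Exactly one pair therefore gives $U(0)=\gamma(1)$, and our map is an isomorphism. For $\varphi=0$ and $\gamma(1)=1$, the identities $M(1)=Q(0)+E(1)$ and $\mathrm B(1,A)=1/A$ give $U=\Omega/M$.

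Now let $\eta>0$, and let $J$ be the automorphism of $\HH_b(0,1)$ multiplying derivatives by $a_1(\eta r,c)/a_1(0,c)=1+O(r)$. By Lemma \ref{symbol}, $B^+_\eta-B^+_0J$ is compact. Our maps thus form an analytic Fredholm family which is invertible for small $\eta$. Hence they are invertible outside a discrete subset of $(0,\infty)$. The preimage $\gamma_\eta$ of $(0,1)$ is meromorphic in $\eta$ and continuous at $\eta=0$.

We have $B^+_0\gamma_\eta=\varphi_\eta:=(B^+_0-B^+_\eta)\gamma_\eta$. As an element of $\HH_{b'}(0,1)$, $\varphi_\eta$ is meromorphic in $\eta$ and tends to $0$ with $\eta$. By \eqref{U}, the corresponding $U_\eta$ extends meromorphically to $\Re z<b'$, and lies in $\mathbb H_{b'}$ once its principal parts at $\mathcal Z$ are removed. This gives \eqref{expansion}.

The value of $MU_\eta$ at $p=p_1$ is meromorphic in $\eta$ and tends to $\Omega(p_1)\neq0$ as $\eta\to0$. So $U_\eta$ has a pole there for all $\eta$ outside a discrete set, and we can choose $\eta>c$.
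\end{proof}

\begin{lem}\label{inner}
The function $B^-1$ is a non-zero element of $\mathrm{span}(r^{-1},r^{-3})$. Let $\psi$ complete it to a real basis of this span. Then
\begin{enumerate}[(i)]
\item $\|\gamma\|+|\alpha|\leq C\|B^-\gamma-\alpha\psi\|$ for all $\gamma\in\HH_b(1,\infty)$ and $\alpha\in\R$;
\item for $\lambda\in\mathcal Z$, we have $F-\mathcal C_{(0,1)}r^\lambda=\alpha_\lambda\psi+\beta_\lambda B^-1$ on $(1,\infty)$, with $\alpha_\lambda\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d_1,d_3\neq0$ be the residues of $1/D$ at $z=-1,-3$. In the basis $d_1r^{-1},d_3r^{-3}$, the restrictions of $F$ and $\mathcal C_{(0,1)}r^\lambda$ to $(1,\infty)$ have coordinates
\begin{align*}
\Big(E(\tfrac32),\,E(\tfrac52)\Big)\qquad\mbox{and}\qquad\Big(\frac{\lambda M(\frac32)}{\lambda+1},\ \frac{\lambda M(\frac52)}{\lambda+3}\Big).
\end{align*}
If $x_0$ is the root of the linear function $Q'$, then $E(\frac52)-x_0E(\frac32)$ is a non-zero multiple of $\int_0^1x^{1/2}(x-x_0)^2\Psi\,dx$. So the first vector is non-zero. The ratio of the entries of the second vector is not real, because $\lambda$ is not real and $M(\frac32),M(\frac52)>0$. The two vectors are thus independent over $\mathbb C$, which proves (ii).

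Extend $\psi$ to an element of $\HH_b$; we keep this extension from now on. Extend $B^-\gamma-\alpha\psi$ to $\varphi\in\HH_b$ with comparable norm. The function $\mathcal C_{(1,\infty)}\gamma+\gamma(1)F-\alpha\psi-\varphi$ is supported in $(0,1]$. Multiply its transform by $D/M$. Since $D$ cancels the poles of $\widehat F$ and $\widehat\psi$, we get
\begin{align*}
\int_1^\infty r^{-z}d\gamma-\frac DM\,\widehat\varphi\in\mathbb H_b .
\end{align*}
On $\Re z=b$, the integral is orthogonal to $\mathbb H_b$, so its norm is at most $C\|\varphi\|$. Hence $\|\gamma-\gamma(1)\|\leq C\|\varphi\|$, and then $\|\gamma(1)B^-1-\alpha\psi\|\leq C\|\varphi\|$. Linear independence gives (i).
\end{proof}

\subsection{Third Part}

We now join the two ends.

\begin{lem}\label{negative}
There is a regular profile $v$ for which $\mathcal N_v$ is invertible and $\sgn\mathcal N_v=-1$.
\end{lem}

\begin{proof}
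Fix $\eta$ as in Lemma \ref{outer}, and put $\psi_\varepsilon:=\psi(\cdot/\varepsilon)$. This dilation multiplies norms by $\varepsilon^{-b}$. We claim that, for small $\varepsilon$ and with norms taken in $\HH_b(\varepsilon,1)$,
\begin{align}\label{apriori}
\|\gamma\|+\varepsilon^{-b}|\alpha|\leq C\big(\|B_\varepsilon\gamma-\alpha\psi_\varepsilon\|+|\gamma(1)|\big),
\end{align}
where $C$ is independent of $\varepsilon$.

Let $\chi$ be a fixed smooth function of $\log r/\log\varepsilon$, equal to $1$ for $r\geq\varepsilon^{1/3}$ and to $0$ for $r\leq\varepsilon^{2/3}$. Then $r\chi'=O(1/|\log\varepsilon|)$. The multipliers $M/D$ and $zM/D$ are bounded and Lipschitz on $\Re z=b$, so their commutators with $\chi$ also have norm $O(1/|\log\varepsilon|)$. The operator $\mathcal P_{\eta,(\varepsilon,1)}$ has norm $o(1)$ when composed with $1-\chi$ on either side. Furthermore,
\begin{align*}
\|(1-\chi)F^+_\eta\|=o(1),\qquad\|\chi F^-_{\varepsilon\eta}(\cdot/\varepsilon)\|+\|\chi\psi_\varepsilon\|=o(\varepsilon^{-b})
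\end{align*}
in $\HH_b$, and $|\gamma(1)|+\varepsilon^{-b}|\gamma(\varepsilon)|\leq C\|\gamma\|$. Let $B^-_\varepsilon$ be $B^-$ transferred to $(\varepsilon,\infty)$ by dilation. It follows from \eqref{B} that
\begin{align*}
B^+_\eta(\chi\gamma)=\chi B_\varepsilon\gamma+o(\|\gamma\|),\qquad B^-_\varepsilon\big((1-\chi)\gamma\big)=(1-\chi)B_\varepsilon\gamma+o(\|\gamma\|).
\end{align*}
Apply Lemma \ref{outer} to $\chi\gamma$ and Lemma \ref{inner}(i) to $(1-\chi)\gamma$. Adding the two estimates and absorbing the errors proves \eqref{apriori}.

For small $\varepsilon$, $v=v_{\eta,\varepsilon}$ is a profile. Consider the system
\begin{align*}
S_v(\varpi\gamma)=\alpha\,c_1\psi_\varepsilon(\cdot/\eta),\qquad\gamma(\eta)=\beta .
\end{align*}
It is Fredholm of index zero. If $\beta=0$, then \eqref{apriori} gives $\alpha=0$ and $\gamma=0$ on $[\varepsilon\eta,\eta]$, so that $\varpi\gamma=S_v(\varpi\gamma)=0$. After composing with $J_v^{-1}$, the system is therefore a bordering of $\mathcal N_v$, continuous in $\varepsilon$. Its reduced matrix is the number $\Delta(\varepsilon)$ determined by
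\begin{align*}
B_\varepsilon\gamma=\Delta(\varepsilon)\psi_\varepsilon,\qquad\gamma(1)=1 .
\end{align*}

We find the asymptotics of $\Delta(\varepsilon)$. Among the non-zero terms $c_\lambda r^\lambda(\log r)^d$ in \eqref{expansion}, keep those with the least $\Re\lambda$, say $b_0$, and among these keep the ones with the greatest $d$. The sums below run over the retained terms. Put
\begin{align*}
\varrho_\varepsilon:=\varepsilon^{b_0}(\log\varepsilon)^d,\qquad c_\lambda(\varepsilon):=c_\lambda\,\varepsilon^{i\Im\lambda}.
\end{align*}
Then $\gamma_*(\varepsilon r)=\varrho_\varepsilon\big(\sum c_\lambda(\varepsilon)r^\lambda+o(1)\big)$ in $\HH_b(0,1)$. Since $B^+_\eta\gamma_*=0$, formula \eqref{B} and Lemma \ref{inner}(ii) give
\begin{align*}
(B_\varepsilon\gamma_*)(\varepsilon\,\cdot)&=\gamma_*(\varepsilon)F^-_{\varepsilon\eta}-\big(\mathcal C_{(0,1)}+\mathcal P_{\varepsilon\eta,(0,1)}\big)\big(\gamma_*(\varepsilon\,\cdot)\big)\\
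&=\varrho_\varepsilon\Big(\sum c_\lambda(\varepsilon)\big(\alpha_\lambda\psi+\beta_\lambda B^-1\big)+o(1)\Big)
\end{align*}
in $\HH_b(1,1/\varepsilon)$. In the same space, $(B_\varepsilon1)(\varepsilon\,\cdot)=B^-1+o(1)$. So the function $\widetilde\gamma:=\gamma_*-\varrho_\varepsilon\sum c_\lambda(\varepsilon)\beta_\lambda$ satisfies
\begin{align*}
\Big\|B_\varepsilon\widetilde\gamma-\varrho_\varepsilon\sum c_\lambda(\varepsilon)\alpha_\lambda\psi_\varepsilon\Big\|=o(\varepsilon^{-b}|\varrho_\varepsilon|),\qquad\widetilde\gamma(1)=1+O(|\varrho_\varepsilon|).
\end{align*}
Comparing with the exact solution by means of \eqref{apriori}, we conclude that
\begin{align*}
\Delta(\varepsilon)=\varrho_\varepsilon\Big(\sum c_\lambda\alpha_\lambda\,\varepsilon^{i\Im\lambda}+o(1)\Big).
\end{align*}

The sum is a real trigonometric polynomial in $\log\varepsilon$. Its coefficients are non-zero, and its frequencies are distinct and non-zero. It therefore has mean zero and positive mean square, so its upper limit is positive and its lower limit is negative. Thus $\Delta(\varepsilon)$ takes both signs.

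By \eqref{sign}, $\sgn\mathcal N_v=-1$ for some $v=v_{\eta,\varepsilon}$. This profile is an a.e.\ limit of regular profiles which equal $r$ outside a fixed compact interval. The continuity of $\mathcal N_v$ finishes the proof.
\end{proof}

\subsection{Fourth Part}

With $v$ from Lemma \ref{negative}, consider the regular profiles $v_t:=(1-t)r+tv$ for $0\leq t\leq1$. Write $f_t$, $S_t$, $\mathcal N_t$ for the associated objects, and let $L_t$ be $dG(f_t)$ on odd functions. Both $L_t$ and $\mathcal N_t$ are analytic Fredholm families, invertible at $t=0$. So they have index zero, and are invertible for all but finitely many $t$. Since $\mathcal N_0=\mathrm{Id}$, the sign of $\mathcal N_t$ changes at some $t_0\in(0,1)$.

Let $Y$ and $Y'$ now be spherical harmonics on $S^l$ and $S^{j-1}$ of any degrees $m$ and $m'$ with $m+m'$ odd. The functions $\gamma(r)Y(\omega)Y'(\omega')$ form a subspace, which we call a \emph{mode} of type $(m,m')$. The odd part of each Sobolev space is an orthogonal sum of modes. The operator $L_t$ commutes with $O(l+1)\times O(j)$, so it preserves each mode, and its action there depends only on the type.

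For every type, fix a bordering of $L_t$ near $t_0$, smooth in $t$. Take the empty bordering for all but finitely many types; this is possible because $\ker L_{t_0}$ has finite dimension. Call a type \emph{critical} if the determinant of its reduced matrix changes sign at $t_0$.

We can arrange that $(4,1)$ is critical. Choose a bordering
\begin{align}\label{border1}
S_t(\varpi\gamma)=\sum\alpha_i\,\varpi\gamma_i,\qquad R_+(\varpi\gamma)=\beta,
\end{align}
with $\gamma_i\in C_c^\infty(0,\infty)$. By \eqref{sign}, its reduced determinant changes sign at $t_0$. With $g$ and $\gamma$ related by \eqref{mode}, consider
\begin{align}\label{border2}
L_tg=\sum\alpha_i\,L_0(\gamma_iYY'),\qquad R_+(\varpi\gamma)=\beta .
\end{align}
By \eqref{link}, every solution of \eqref{border2} solves \eqref{border1}. So the system \eqref{border2} is injective. Having index zero, it is a bordering, and it has the same reduced matrix.

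Among the finitely many critical types with $m\geq4$ and $m'\geq1$, choose $(m,m')$ maximal in the coordinatewise order. Let $\mathcal X$ be the class of odd functions which
\begin{itemize}
\item are even in $\omega_2$, and change sign under rotation by $\pi/m$ in the $(\omega_1,\omega_2)$-plane;
\item have the same two properties in $\omega'$, with $m'$ in place of $m$ (for $j=1$: are odd in $\omega'$).
\end{itemize}
By \eqref{odd} and equivariance, $g\mapsto G(f_t+g)$ preserves $\mathcal X$. This class is a sum of modes whose types are coordinatewise at least $(m,m')$. The type $(m,m')$ occurs exactly once, with $Y=\Re(\omega_1+i\omega_2)^m$ and the analogous $Y'$. The direct sum of our borderings is thus a bordering $R_\pm$ of $L_t$ on $\mathcal X$ whose reduced determinant $\det\Delta(t)$ changes sign at $t_0$.

By Lemma \ref{analytic} and the Implicit Function Theorem, the system
\begin{align*}
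G(f_t+g)=R_-\alpha,\qquad R_+g=\beta
\end{align*}
has a unique small solution $g(t,\beta)\in\mathcal X\cap H^{k+1}$, $\alpha(t,\beta)$ for $(t,\beta)$ near $(t_0,0)$. We have $\alpha(t,0)=0$ and $\partial_\beta\alpha(t,0)=\Delta(t)$.

Suppose that $\alpha(t,\beta)\neq0$ for all $(t,\beta)$ near $(t_0,0)$ with $\beta\neq0$. Then the Brouwer degree of $\alpha(t,\cdot)$ on a small ball is independent of $t$. But it equals $\sgn\det\Delta(t)$ for $t\neq t_0$, a contradiction. Hence there are pairs $(t,g)$ arbitrarily close to $(t_0,0)$, with $g\neq0$ odd and $G(f_t+g)=0$.

These solutions are smooth. Let $\Pi$ be the projection onto spherical harmonics of degree at most $m_*$, where $m_*$ is so large that $\Pi$ is injective on $\ker L_{t_0}$. Then $(L_{t_0},\Pi)$ has a bounded left inverse on odd functions. By the Implicit Function Theorem, an odd $g$ near $0$ is a smooth function of the triple $(f,G(f+g),\Pi g)$, for even $f$ near $f_{t_0}$. Apply this to $f_t\circ O$ and $g\circ O$, with $O\in SO(n)$ near the identity. The triple is $(f_t\circ O,0,(\Pi g)\circ O)$, which is smooth in $O$. So $O\mapsto g\circ O\in H^{k+1}$ is smooth, and $g\in C^\infty$.

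The body $K:=K_{f_t+g}$ is smooth with positive curvature, it satisfies \eqref{max}, and $K\neq-K$. Suppose it had a centre $x_0\neq0$, and take $\xi=x_0/|x_0|$. Then $W_{K,\xi}$ would be maximal at both $0$ and $2|x_0|$. By strict convexity, the section at height $|x_0|$ contains the Minkowski average of these two sections in its relative interior. Its quermassintegral would then be strictly larger, which is impossible. \qed

\section{Quermassintegrals of Central Sections}

Gardner \cite[Problem 7.6]{Ga} asked whether an origin-symmetric convex body in $\R^3$ is determined by the perimeters of its central plane sections. Yaskin \cite{Y} proved that this is so within the class of origin-symmetric polytopes. Ryabogin and Yaskin \cite{RY2} gave counterexamples which are not origin-symmetric; their paper also discusses the question for other quermassintegrals and cites further partial results. The case $n=3$ of the next theorem answers Gardner's question.

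\begin{thm}\label{gardner}
Let $n\geq3$ and $1\leq l\leq n-2$. There are origin-symmetric convex bodies $K_1\neq K_2$ in $\R^n$, with $C^\infty$ boundaries of positive curvature, such that
\begin{align*}
W_l\big(K_1\cap\xi^\perp\big)=W_l\big(K_2\cap\xi^\perp\big)\quad\mbox{for all}\quad\xi\in S^{n-1}.
\end{align*}
\end{thm}

\begin{proof}
Let $v$ be a regular profile and $Y$ a spherical harmonic of degree $4$ on $S^l$. Replace the function in \eqref{mode} by the even function
\begin{align*}
g=\rho^{-j}(1+r^2)^{1/2}\gamma(r)Y(\omega).
\end{align*}
By \eqref{dPhi}, we can write
\begin{align*}
|\zeta|^{-1}d\Phi(f_v)g(\xi)=\int\delta(\ip X\zeta)\,gh\,\Theta\,dA=:|S^l||S^{j-1}|\,Y(e)\,\mathcal G(q).
\end{align*}
Put $\widetilde{\mathcal T}_v\gamma:=-q\,\mathcal G'(q)$.

When the derivative falls on $\delta$, we obtain exactly $\mathcal T_v\gamma$. This follows from \eqref{dPhi}, because
\begin{align*}
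g\,\partial_q\ip X\zeta=\rho^{1-j}\gamma(r)Y(\omega)\ip{\omega'}{e'}.
\end{align*}
When it falls on $\Theta$, the square bracket in \eqref{T} acquires the additional term
\begin{align*}
-(1+r^2)^{(1-j)/2}N^{-l}P_4(y)\;r\,\partial_q\big((NRr)^l\Theta\big)\,\gamma\,\frac{dr}r,
\end{align*}
where $\partial_q$ is taken with $r,y,y'$ fixed.

The coefficient of $\gamma\,dr/r$ here is affine in $k_0$ and has the form described in (a). Its $k_0$ part vanishes at $y=y'=1$, since $\xi_T$ then lies in the $r$ direction for every $q$. The whole coefficient vanishes at $r=0$. So the modified functions $w_i$ still satisfy (a), (b), and (c). For the ball, $\Theta$ is a constant multiple of $(1-\ip X\xi^2)^{-l/2}$, so the additional term vanishes and \eqref{ball} is unchanged.

No other properties of the $w_i$ were used in Section 4. Consequently, \eqref{link} and Lemma \ref{negative} hold for the operators built from $\widetilde{\mathcal T}_v$.

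Now repeat the Fourth Part with the map
\begin{align*}
g\mapsto\Phi(f_t+g)-\Phi(f_t-g)
\end{align*}
on even functions. It is odd in $g$, equivariant, and analytic by Lemma \ref{analytic}. By Lemma \ref{linear}, its derivative $2\,d\Phi(f_t)$ is Fredholm, and invertible at $t=0$. This time the type $(4,0)$ is critical. Take the largest even $m\geq4$ for which $(m,0)$ is critical, and in the definition of $\mathcal X$ use even functions which do not depend on $\omega'$. The degree and smoothness arguments give some $t$ and a small smooth even $g\neq0$ with $\Phi(f_t+g)=\Phi(f_t-g)$. Take $K_1:=K_{f_t+g}$ and $K_2:=K_{f_t-g}$.
\end{proof}

\begin{rem*}
The bodies $K_1$ and $K_2$ produced here are distinct but congruent: one is the image of the other under a rotation by $\pi/m$.
\end{rem*}

\end{document}
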